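\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\ad}{\mathcal A}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ran}{Ran}

\begin{document}
\title{Sharp Bounds and Optimal Packings for \\ Spectral Gaps of Periodic Schr\"odinger Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The gap-to-midgap ratio measures the relative width of a gap in the spectrum of a periodic Schr\"odinger operator. Kao and Osting asked for its maximum, for the $m$-th gap, among potentials with given periods and $0\le V\le V_+$. In one dimension, we show that every maximizer consists of $m$ identical, equally spaced barriers. In two and three dimensions, we prove for every $m$, with no geometric assumption, that the ratio is smaller than the one formed from the first two Dirichlet eigenvalues of a ball. As $V_+\to\infty$, the optimal value falls short of this bound by $(C_d+o(1))(R^2V_+)^{-3/2}$, where $C_d$ is explicit and $R$ is the radius of a densest packing of $m$ equal balls in the torus. The wells of the maximizers converge to such packings. The proof also yields the Payne--P\'olya--Weinberger conjecture for all consecutive Dirichlet eigenvalues in three dimensions, with its equality cases.
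\end{abstract}

\maketitle

\section{Introduction}
A periodic medium blocks waves whose energies lie in a spectral gap. It is natural to ask how wide such a gap can be, and which media make it widest. We study these questions for Schr\"odinger operators, in the setting of Kao and Osting \cite{KO}.

Let $\Gamma\subset\R^d$ be a lattice, let $V\ge0$ be bounded and $\Gamma$-periodic, and let $H_V=-\Delta+V$ on $L^2(\R^d)$. For each quasi-momentum $k$, let $E_1(k)\le E_2(k)\le\cdots$ be the eigenvalues of $H_V(k)=-(\nabla+ik)^2+V$ on $\R^d/\Gamma$. The edges of the $m$-th gap and its \emph{gap-to-midgap ratio} are
\[
\alpha_m=\max_kE_m(k),\qquad \beta_m=\min_kE_{m+1}(k),\qquad G_m[V]=2\,\frac{\beta_m-\alpha_m}{\beta_m+\alpha_m}.
\]
Let $\ad(\Gamma,V_+)$ be the set of $\Gamma$-periodic potentials with $0\le V\le V_+$. The maximum $G^\star_{m,\Gamma,V_+}$ of $G_m$ over this set is attained \cite[Theorem 1.1]{KO}.

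Write $j_{\nu,k}$ for the $k$-th positive zero of the Bessel function $J_\nu$, and set
\[
a=j_{d/2-1,1}^2,\qquad b=j_{d/2,1}^2,\qquad g_d=2\,\frac{b-a}{b+a},\qquad C_d=\frac{4ab\,(b-a-d+1)}{3(a+b)^2}.
\]
Thus $a$ and $b$ are the first two Dirichlet eigenvalues of the unit ball, $g_2\approx0.8697$, and $g_3\approx0.6867$.

\begin{thm}\label{t:bound}
Let $d\in\{2,3\}$. For every $m\ge1$ and every bounded periodic $V\ge0$, we have $\beta_m/\alpha_m<b/a$. Equivalently, $G_m[V]<g_d$.
\end{thm}

The \emph{packing radius} $R_{m,\Gamma}$ is the largest $R$ for which there are points $y_1,\dots,y_m$ such that the open balls $B_R(y_i+\gamma)$, $1\le i\le m$, $\gamma\in\Gamma$, are pairwise disjoint. Such a family with $R=R_{m,\Gamma}$ is an \emph{optimal packing}.

\begin{thm}\label{t:asym}
Let $d\in\{2,3\}$, and fix $m\ge1$ and $\Gamma$. As $V_+\to\infty$,
\begin{equation}\label{e:asym}
G^\star_{m,\Gamma,V_+}=g_d-C_d\,R_{m,\Gamma}^{-3}\,V_+^{-3/2}+o\big(V_+^{-3/2}\big).
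\end{equation}
Moreover, for every sequence of maximizers with $V_+\to\infty$ there are a subsequence and an optimal packing with the following properties. The potentials tend to zero in measure on each ball of the packing. The spectral projections onto the first $m$ bands converge in operator norm to the projection onto the closed span of the Dirichlet ground states of the balls.
\end{thm}

At infinite contrast, the problem becomes that of maximizing a ratio of consecutive Dirichlet eigenvalues $\lambda_j(\Omega)$. Our argument solves this problem as well.

\begin{thm}\label{t:ppw}
Let $d\in\{2,3\}$. For every bounded open set $\Omega\subset\R^d$ and every $m\ge1$,
\[
\lambda_{m+1}(\Omega)/\lambda_m(\Omega)\le b/a.
\]
Equality holds if and only if, up to a set of capacity zero, $\Omega$ is the disjoint union of $m$ balls of a common radius $R$ and a possibly empty open set $\Omega'$ with $\lambda_1(\Omega')\ge b/R^2$.
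\end{thm}

\subsection*{Overview}
In one dimension, we cut a potential into $m$ shorter periodic ones and deduce that maximizers repeat $m$ times in each period (Theorem \ref{t:1d}).

In higher dimensions, we multiply a spinor $u$, with components in the first $m$ bands, by a matrix $M(x-y)$ built from Bessel functions and Pauli matrices. An index argument provides $y$ and $u$ for which the product is orthogonal to all of these bands (Proposition \ref{p:center}). The energy of the product contains a spin--orbit term of indefinite sign, which is controlled in Proposition \ref{p:spin}. This gives Theorems \ref{t:bound} and \ref{t:ppw}. Near equality, the same estimate forces $m$ spherical wells to form, and a boundary layer at the wall of one well produces the second term of \eqref{e:asym}.

\subsection*{Related work}
Kao and Osting \cite{KO} proved that a one-dimensional maximizer has $m$ barriers. They observed numerically that the barriers repeat periodically, and left this open at finite contrast. In the plane, they obtained the limit $g_2$ for $m=1$ assuming that maximizers take two values and vanish on a set compactly contained in a cell. For $m\ge2$ they assumed in addition that this set consists of $m$ disks \cite[Proposition 4.7, Corollary 4.10]{KO}. Theorems \ref{t:bound} and \ref{t:asym} remove both assumptions, and they determine the size and arrangement of the disks. For photonic crystals, centroidal Voronoi tessellations \cite{SH} and optimal toric packings \cite{toric} have been proposed as design rules on numerical grounds.

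The inequality in Theorem \ref{t:ppw} goes back to a conjecture of Payne, P\'olya and Weinberger \cite{PPW}. In every dimension, it was proved for $m\le3$ by Ashbaugh and Benguria \cite{AB92,AB93}, and for $m=4$ by Song and Zhang \cite{SZ} and by Shi \cite{Shi}. Huang, Song, Zhou and Zou \cite{HSZZ} recently proved it for all $m$ in the plane. To our knowledge, the case $d=3$, $m\ge5$ was open. These results do not directly apply to periodic operators, because restriction to a bounded domain can create eigenvalues inside a gap.

The work closest to ours is \cite{HSZZ}, and our proof of the upper bound has the same plan. There, the center of a complex trial function is found by a winding number, the real and imaginary parts are treated differently, and the resulting inequality is proved mode by mode. We also use the Bessel quotient of \cite{AB92} and the energy identity of \cite{SZ}, which extends an estimate of Li, Tang and Zhang \cite{LTZ}. The new ingredients are the spinor inequality with a decaying weight, the choice of center for a projection of infinite rank, and the analysis at finite contrast. The choice of center is related to the Clifford spectrum \cite{Loring} and to the method of Vafa and Witten \cite{VW}. Its proof is a Chern character computation in the spirit of \cite{Connes}.

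\subsection*{Outline}
Section \ref{s:1d} treats one dimension. Section \ref{s:eig} constructs and estimates the trial functions. Section \ref{s:opt} proves Theorems \ref{t:bound}--\ref{t:ppw} and compares lattices. Section \ref{s:disc} lists what remains open.

\section{One-dimensional case}\label{s:1d}
Let $\Gamma=X\mathbb Z$. We use two results of \cite{KO}. First, a maximizer $V$ of $G_m$ takes only the values $0$ and $V_+$. If $\psi_\alpha,\psi_\beta$ are real normalized eigenfunctions at the gap edges $\alpha<\beta$, and $\omega=\psi_\beta^2/\beta-\psi_\alpha^2/\alpha$, then almost everywhere
\begin{equation}\label{e:switch}
V=V_+\ \text{ on }\{\omega>0\},\qquad V=0\ \text{ on }\{\omega<0\}
\end{equation}
\cite[Theorem 2.3]{KO}. Second, for $m=1$ a maximizer has one barrier per period \cite[Theorem 2.5]{KO}.

\begin{thm}\label{t:1d}
For all $m\ge1$ and $V_+>0$, every maximizer of $G_m$ over $\ad(X\mathbb Z,V_+)$ has period $X/m$ and maximizes $G_1$ over $\ad(\frac Xm\mathbb Z,V_+)$. In particular, its $m$ barriers are identical and equally spaced.
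\end{thm}

\begin{proof}
The Pr\"ufer angle of a real solution at energy $E$ satisfies $\theta'=\cos^2\theta+(E-V)\sin^2\theta$. For a potential of period $T$, the rotation number $\lim_{x\to\infty}\theta(x)/x$ equals $j\pi/T$ exactly when $E\in[\alpha_j,\beta_j]$; see \cite{Eastham,JM}.

Let $\Phi(T)=G^\star_{1,T\mathbb Z,V_+}$, which is positive. This function is strictly increasing. Indeed, dilating a maximizer of period $T$ to period $T'>T$ preserves $G_1$ and gives barriers of height $V_+T^2/T'^2<V_+$, so the result is admissible but not a maximizer.

Let $V$ maximize $G_m$. Comparison with potentials of period $X/m$ gives $G_m[V]\ge\Phi(X/m)$. The plane curve $z=(\theta_\alpha,\theta_\beta)$, formed from the angles of $\psi_\alpha$ and $\psi_\beta$, satisfies $z(x+X)=z(x)+m(\pi,\pi)$. By Hopf's chord theorem \cite{Hopf}, a plane continuum with a chord $\zeta$ also has the chord $\zeta/m$. Hence $z(x_1)-z(x_0)=(\pi,\pi)$ for some $x_0,x_1\in[0,X]$. Since the angles cross multiples of $\pi$ only upward, $x_0<x_1$. The periodic extension $V_1$ of $V|_{[x_0,x_1]}$ has period $T_1=x_1-x_0$ and rotation number $\pi/T_1$ at both $\alpha$ and $\beta$. Its first gap therefore contains $(\alpha,\beta)$.

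Delete $[x_0,x_1]$ from $[0,X]$, join the remaining pieces, and lower both angles by $\pi$ on the second piece. We obtain solutions of the angle equations with total increment $(m-1)(\pi,\pi)$, and can repeat the construction. This yields admissible potentials $V_1,\dots,V_m$, with periods satisfying $T_1+\dots+T_m=X$, such that
\[
\Phi(T_i)\ge G_1[V_i]\ge G_m[V]\ge\Phi(X/m).
\]
Thus every $T_i$ equals $X/m$, and equality holds throughout. In particular, $\alpha$ and $\beta$ are the edges of the first gap of $V_1$, where the Floquet multiplier is $-1$. So $(\psi_\alpha,\psi_\beta)$ and $-(\psi_\alpha,\psi_\beta)(\cdot+X/m)$ have the same Cauchy data at $x_0$.

The Wronskian of $\psi_\alpha$ and $\psi_\beta$ never vanishes. Otherwise the two angles would agree modulo $\pi$ at some point, and by Sturm comparison $\theta_\beta$ would gain more than $\theta_\alpha$ over the next period. It follows that all zeros of $\omega$ are simple. Near any point where the above Cauchy data agree, $\omega$ and $\omega(\cdot+X/m)$ therefore have the same sign, and \eqref{e:switch} gives $V=V(\cdot+X/m)$ there. The set of such points is thus open as well as closed, so it is $\R$.
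\end{proof}

\section{The eigenvalue problem in two and three dimensions}\label{s:eig}
From now on $d\in\{2,3\}$. Let $r=|x|$, let $B$ be the unit ball, and let $\phi$ be its positive normalized Dirichlet ground state, extended by zero. Put $\delta=b-a$ and $c=(\delta-d+1)/3$. The only numerical input is
\begin{equation}\label{e:num}
5.78<a<5.79,\quad b>14.68\quad(d=2);\qquad 9.86<a<9.87,\quad b>20.19\quad(d=3).
\end{equation}
In particular, $3c>7.8$. The unmarked norm of a function is its $L^2$ norm.

\subsection{Trial functions}
Following \cite{AB92}, let $f(r)$ for $r<1$ be the multiple of $J_{d/2}(\sqrt b\,r)/J_{d/2-1}(\sqrt a\,r)$ that tends to $1$ as $r\to1$, and let $f(r)=1$ for $r\ge1$. Set
\[
h=1-f^2,\qquad \rho=f^2/r^2,\qquad\text{and, for $0<r<1$,}\qquad p=-r\phi'/\phi,\qquad q=rf'/f.
\]
The following facts are proved in Appendix \ref{s:app}.

\begin{lem}\label{l:bessel}
On $[0,1]$, $f(r)/r$ is a positive analytic function of $r^2$, and $h=c(1-r)^2+O((1-r)^3)$. For $0<r<1$,
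\[
q\ge1-r^2,\qquad p\ge\frac{2r^2}{1-r^2}+\frac{d-2}2\,r^2.
\]
In particular, $h>0$ and $h'<0$ on $(0,1)$.
\end{lem}

Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. With indices running from $1$ to $d$, define
\[
F_j=f(r)\frac{x_j}r,\qquad M=\sigma\cdot F=\sum_j\sigma_jF_j,\qquad K=-\sum_{j<k}\sigma_j\sigma_k(x_j\partial_k-x_k\partial_j).
\]
Then $F_j\in W^{2,\infty}(\R^d)$, the matrix $M$ is Hermitian, and $M^2=f^2$. The spin--orbit operator $K$ is symmetric on the unit sphere $\Sp$, commutes with $\Delta_\Sp$, and satisfies
\begin{equation}\label{e:K}
K^2+(d-2)K=-\Delta_\Sp.
\end{equation}
We use the real inner product $u\cdot u'=\operatorname{Re}(u^*u')$ on $\C^2$, and write $\langle u,u'\rangle=\int u\cdot u'$. Define the following forms, all continuous on $H^1(\R^d;\C^2)$:
\begin{gather*}
D_t(u)=\int|\nabla u|^2-t|u|^2,\qquad \Lambda(u)=2\int\rho\,u\cdot Ku,\\
L_B(u)=\int_Bh\phi^2\Big|\nabla\frac u\phi\Big|^2,\qquad L(u)=L_B(u)+\int_{B^c}\Big(\delta-\frac{d-1}{r^2}\Big)|u|^2.
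\end{gather*}
The weight in the last integral is at least $3c$.

\begin{lem}\label{l:id}
For $u\in H^1(\R^d;\C^2)$, we have $D_b(Mu)=D_a(u)-L(u)+\Lambda(u)$.
\end{lem}

\begin{proof}
We may take $u\in C_c^\infty$. We first recall the identity $D_a(u)-\sum_jD_b(F_ju)=L(u)$ of \cite[Proposition 3.2]{SZ}. After an integration by parts, its left side is $\int h|\nabla u|^2+W|u|^2$, where $W=-a+\sum_jF_j(\Delta+b)F_j$. Outside $B$, $W=\delta-(d-1)/r^2$. Inside $B$, the equation $(\Delta+b)(F_j\phi)=0$ gives $W=\dv(h\nabla\phi)/\phi$. The substitution $u=\phi\,(u/\phi)$ then gives $L_B(u)$, with no boundary term because $h\phi'/\phi\to0$ as $r\to1$.

The remaining terms of $D_b(Mu)$ come from the operator
\[
-\sum_{j<k}\sigma_j\sigma_k\big(F_j\circ\Delta\circ F_k-F_k\circ\Delta\circ F_j\big)=-2\sum_{j<k}\sigma_j\sigma_k(F_j\nabla F_k-F_k\nabla F_j)\cdot\nabla=2\rho K.\qedhere
\]
\end{proof}

\subsection{Choice of the center}
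Suppose that $\beta_m>\alpha_m$, and let $P$ be the spectral projection of $H_V$ onto $[0,\alpha_m]$. It acts on spinors componentwise. Let $Y$ be a primitive cell, let $\chi_\gamma$ be the indicator of $Y+\gamma$, and write $\langle x\rangle=1+|x|$. With $\|\cdot\|_1$ the trace norm, the scalar projection satisfies
\begin{equation}\label{e:decay}
\tr(\chi_0P\chi_0)=m,\qquad \|\chi_\gamma P\chi_{\gamma'}\|_1\le C(l)\langle\gamma-\gamma'\rangle^{-l}\quad\text{for every }l.
\end{equation}
Indeed, these blocks are the Fourier coefficients of the rank $m$ spectral projections of the $k$-quasiperiodic problems on $Y$, which are smooth and periodic in $k$. By the Riesz formula, their $k$-derivatives are controlled by $(H_V(k)-z)^{-1}$ and $(\nabla+ik)(H_V(k)-z)^{-1}$ on a contour through the gap. Since $V\ge0$, the constants $C(l)$ depend only on $m$, $Y$, and upper bounds for $\alpha_m$ and $(\beta_m-\alpha_m)^{-1}$.

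\begin{prop}\label{p:center}
There are $y\in\R^d$ and a nonzero $u\in L^2(\R^d;\C^2)$ such that $Pu=u$ and $PM(\cdot-y)u=0$.
\end{prop}

\begin{proof}
Call a family of operators $A_y$, $y\in\R^d$, \emph{covariant} if $A_{y+\gamma}$ is the translate of $A_y$ by $\gamma$, for each $\gamma\in\Gamma$. Say that it has \emph{order} $s\ge0$ if, in addition, its blocks are smooth in $y$ and
\[
\|\chi_\gamma\,\partial_y^\kappa A_y\,\chi_{\gamma'}\|_1\le C(\kappa,l)\langle\gamma-y\rangle^{-s}\langle\gamma-\gamma'\rangle^{-l}\qquad\text{for all }\kappa,l.
\]
Orders add under products. Summing over the diagonals $\gamma-\gamma'=\text{const}$ shows that a family of order $s$ is smooth in the Schatten class $\mathfrak S_t$ whenever $t\ge1$ and $ts>d$. Let $N$ be a smooth matrix function with $\partial^\kappa N=O(\langle x\rangle^{-s-|\kappa|})$, and put $N_y=N(\cdot-y)$. By \eqref{e:decay}, $N_yP$ and $PN_y$ have order $s$. Subtracting the constant $N(\gamma-y)$ in each block shows that $[N_y,P]$ has order $s+1$.

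Now take $N=\sigma\cdot\tilde F$, where $\tilde F$ is a smooth uniform approximation of $F$ that equals $x/r$ for $r\ge2$. Let $T_y=PN_yP$, acting on the spinors in $\Ran P$. The family
\[
P-T_y^2=P(1-N_y^2)P-P[N_y,P]^2P
\]
has order $2$, so it is compact. Letting $\tilde F\to F$, we see that the self-adjoint operators $PM(\cdot-y)P$ are Fredholm on $\Ran P$. Suppose the proposition is false. Then these operators are invertible, uniformly in $y$ by continuity and covariance. Fix $\tilde F$ so close to $F$ that the $T_y$ are also uniformly invertible.

Let $\dd$ denote the exterior derivative in $y$, and put $\sigma_*=\sigma_1\cdots\sigma_d$. The form $\dd T=P\,\dd N_y\,P$ has order $1$. Commuting the inner factors $P$ to the right shows that $(\dd T)^d-P(\dd N_y)^dP$ has order $d+1$. Moreover, $(\dd N_y)^d=0$ for $|x-y|>2$, because $N$ factors through $\Sp$ there. So $(\dd T)^d$ has order $d+1$ and is of trace class. We evaluate
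\[
I=\int_Y\tr\big(\sigma_*(\dd T)^d\big)
\]
in two ways.

First, let $\Sigma=\sgn T$ and $A=\Sigma-T=(P-T^2)(T+\Sigma)^{-1}$. The family $A$ is covariant and smooth in $\mathfrak S_{(d+1)/2}$, while $\dd T$ and $\dd\Sigma$ are smooth in $\mathfrak S_{d+1}$. We have
\[
(\dd\Sigma)^d-(\dd T)^d=\dd\sum_{i=0}^{d-1}(-1)^i(\dd\Sigma)^iA\,(\dd T)^{d-1-i}.
\]
By H\"older's inequality, the sum is smooth in trace class. Its trace against $\sigma_*$ is periodic, so $I=\int_Y\tr(\sigma_*(\dd\Sigma)^d)$. But $\Sigma^2=P$, so $\Sigma$ anticommutes with $\dd\Sigma$. Also $\sigma_*\Sigma=(-1)^{d-1}\Sigma\sigma_*$. Hence $\sigma_*(\dd\Sigma)^d$ anticommutes with the involution $\Sigma$, and its trace vanishes. Thus $I=0$.

Second, covariance and Stokes' theorem give
\[
I=\int_{\R^d}\tr\big(\chi_0\sigma_*(\dd T)^d\chi_0\big)=\lim_{R\to\infty}\int_{|y|=R}\tr\big(\chi_0\sigma_*T(\dd T)^{d-1}\chi_0\big).
\]
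Write $y=R\omega$. As $R\to\infty$, the function $\omega\mapsto N(x-R\omega)$ tends to $-\sigma\cdot\omega$ in $C^1(\Sp)$, locally uniformly in $x$, and its $C^1$ norm is at most $C\langle x\rangle$. Expand the trace in blocks. By \eqref{e:decay} and dominated convergence,
\begin{equation}\label{e:degree}
I=(-1)^dm\int_\Sp\tr_{\C^2}\big(\sigma_*(\sigma\cdot\omega)(\sigma\cdot\dd\omega)^{d-1}\big)=(-1)^dm\,d!\,|B|\tr_{\C^2}(\sigma_*^2).
\end{equation}
Since $\sigma_*^2=-1$, this is nonzero, a contradiction.
\end{proof}

\subsection{The spin--orbit term}
Given a unit vector $e\in\C^2$, we split a spinor as
\begin{equation}\label{e:split}
u=ve+w,\qquad v=e\cdot u,\qquad e\cdot w=0.
\end{equation}
Here $v$ is real valued. A subscript $\ell$ denotes the component in the spherical harmonics of degree $\ell$, and $\lambda=\ell(\ell+d-2)$. We write $\|\cdot\|_\Sp$ for the $L^2$ norm in the angular variable at a fixed radius. Note that $Ku_0=0$.

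\begin{lem}\label{l:alg}
For $\ell\ge1$ and $\mu\ge2\ell$,
\[
2\int_\Sp u_\ell\cdot Ku_\ell\le\frac{4\lambda}{\mu+2d-4}\|v_\ell\|_\Sp^2+\mu\|w_\ell\|_\Sp^2.
\]
\end{lem}

\begin{proof}
Write $v_\ell e=\|v_\ell\|_\Sp z_0$, where $z_0$ is $e$ times a real normalized spherical harmonic. The matrices $\sigma_j\sigma_k$ with $j<k$ are skew-Hermitian, so $z_0\cdot Kz_0=0$. By \eqref{e:K}, $z_1=Kz_0/\sqrt\lambda$ has norm one, $Kz_1=\sqrt\lambda\,z_0-(d-2)z_1$, and $K\le\ell$ in degree $\ell$. Write $w_\ell=tz_1+z$ with $t\in\R$ and $z$ orthogonal to $z_0,z_1$. Then
\[
2\int_\Sp u_\ell\cdot Ku_\ell\le4\sqrt\lambda\,\|v_\ell\|_\Sp\,t-(2d-4)t^2+2\ell\|z\|_\Sp^2.
\]
Apply Young's inequality to the first term.
\end{proof}

\begin{lem}\label{l:hardy}
For $\ell\ge1$, let $s=2\lambda/(\lambda+d-1)\in[1,2)$. Then $L_B(u_\ell)\ge2s\int_B\rho|u_\ell|^2$ for every $u\in H^1$.
\end{lem}

\begin{proof}
It suffices to consider a smooth function $u_\ell$ equal to a real $z(r)$ times a normalized harmonic. Put $\theta=r^2/(1-r^2)$ and $Z=s(1+\theta)$. Expand
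\[
0\le\int_0^1h\phi^2\Big(\Big(\frac z\phi\Big)'-\frac Zr\,\frac z\phi\Big)^2r^{d-1}\,dr
\]
and integrate the cross term by parts. The boundary term $hZz^2r^{d-2}$ vanishes at both ends, so
\[
L_B(u_\ell)\ge\int_0^1\big(hQ+2f^2qZ\big)z^2r^{d-3}\,dr,\qquad Q=\lambda-Z^2-rZ'-(d-2)Z+2pZ.
\]
Lemma \ref{l:bessel} gives $qZ\ge s$ and $2pZ\ge4s\theta(1+\theta)+(d-2)s\theta$. Since $rZ'=2s\theta(1+\theta)$ and $\lambda/s=(d-1)/(2-s)$,
\[
\frac Qs\ge\frac{(s-1)(s+d-3)}{2-s}-2(s-1)\theta+(2-s)\theta^2\ge\frac{\big(s-1-(2-s)\theta\big)^2}{2-s}\ge0.\qedhere
\]
\end{proof}

The planar argument of \cite{HSZZ} adds $D_a(w)$ to $L(u)$ in order to dominate $\Lambda(u)$. This leaves the potential $b-2a$ at infinity, which is about $3.12$ for $d=2$ but only $0.45$ for $d=3$. We therefore damp the added term by the weight
\[
\tau=\min(1,r^{-2}).
\]

\begin{prop}\label{p:spin}
Let $u\in H^1(\R^d;\C^2)$ be split as in \eqref{e:split}, with $\int_{\partial B}w=0$. Then
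\begin{equation}\label{e:spin}
\Lambda(u)+\frac25\int_{B^c}|u|^2\le L(u)+\int\Big(\nabla(\tau w)\cdot\nabla w-a\tau|w|^2-\frac a8(1-\tau)^2|w|^2\Big).
\end{equation}
\end{prop}

\begin{proof}
By density we may take $u\in C_c^\infty$. All the forms are diagonal in $\ell$, and $L(u)=L(v)+L(w)$. For $\ell\ge1$, put $n=\lambda-d+1$ and apply Lemma \ref{l:alg} at each radius with
\[
\mu=1+\tau^{-1}+n\tau.
\]
The condition $\mu\ge2\ell$ is clear for $\ell=1$. For $\ell\ge2$, it follows from $\mu\ge1+2\sqrt n$ and $n\ge\ell^2-1\ge(\ell-\frac12)^2$. The terms in $v$ and in $w$ can now be treated separately.

\emph{Terms in $v$.} In $B$ we have $\mu+2d-4=\lambda+d-1$, so the term in $v_\ell$ is at most $L_B(v_\ell)$ by Lemma \ref{l:hardy}. Outside $B$ we have $\rho=\tau$ and $\mu+2d-4\ge\lambda\tau$. There the coefficient of $v_\ell^2$ on the left is at most $4+\frac25<3c$. The case $\ell=0$ is immediate.

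\emph{Terms in $w$.} Let $z(r)$ be a coefficient of $w_\ell$ in a real orthonormal basis, and consider the right side of \eqref{e:spin} minus our bound for the left side. For $\ell\ge1$, we have $\rho\mu\le2\rho+n/r^2$ in $B$, and $L_B$ absorbs the term $2\rho$ by Lemma \ref{l:hardy}. The contribution of $B$ is therefore at least
\[
\int_0^1\Big(z'^2+\frac{d-1}{r^2}z^2-az^2\Big)r^{d-1}\,dr=\int_0^1\phi'^2\Big(\frac z{\phi'}\Big)'^{\,2}r^{d-1}\,dr-(d-1)z(1)^2\ge-(d-1)z(1)^2.
\]
Here we used that $-\phi'$ is a positive solution of the associated equation on $(0,1]$, and that $\phi''/\phi'=-(d-1)$ at $r=1$. For $\ell=0$ we have $z(1)=0$, and the same lower bound holds because $a=\lambda_1(B)$.

For $\ell\ge1$, the contribution of $B^c$ is
\begin{gather}
\int_1^\infty\big(\tau z'^2+\tau'zz'+Uz^2\big)r^{d-1}\,dr,\label{e:ext}\\
U=\delta-\tfrac75-(a+d)\tau+(d-1)\tau^2-\tfrac a8(1-\tau)^2.\notag
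\end{gather}
For $\ell=0$, $U$ is replaced by the larger function $U+1+\tau-(d-1)\tau^2$. It remains to show that \eqref{e:ext} is at least $(d-1)z(1)^2$.

Put $\psi=\frac52-(\frac92-d)\tau$, so that
\[
-(d-1)z(1)^2=\int_1^\infty\big((\tau+\psi)r^{d-2}z^2\big)'\,dr.
\]
Adding this to \eqref{e:ext} gives $\int_1^\infty\big((z'/r+\psi z)^2+\Theta z^2\big)r^{d-1}\,dr$, where
\[
\Theta=\delta-\frac{153}{20}-\frac a8(1-\tau)^2+
\begin{cases}
(\frac{21}2-a)\tau-\frac94\tau^2,&d=2,\\[2pt]
(7-a)\tau+\frac14\tau^2,&d=3.
\end{cases}
\]
In both cases $\Theta$ is a concave function of $\tau\in[0,1]$. By \eqref{e:num}, its values at $\tau=0$ and $\tau=1$ exceed $0.5$ and $3.6$ when $d=2$. They exceed $1.4$ and $0.04$ when $d=3$. Hence $\Theta>0$.
\end{proof}

\section{Optimization problem in two and three dimensions}\label{s:opt}
The dilation $V\mapsto R^2V(R\,\cdot)$ multiplies the spectrum by $R^2$ and preserves $G_m$. We use it to normalize $\alpha_m$.

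\subsection{The upper bound}
\begin{proof}[Proof of Theorem \ref{t:bound}]
We may assume that $\beta_m>\alpha_m=a$ and, after a translation, that Proposition \ref{p:center} holds with $y=0$. On $\Ran P$, the operator $S=a-H_V$ satisfies $0\le S\le a$. Therefore
\begin{equation}\label{e:S}
\|Sz\|^2\le a\langle z,Sz\rangle\qquad\text{for }z\in\Ran P.
\end{equation}
Since $PMu=0$, we have $(\beta_m-b)\|fu\|^2\le D_b(Mu)+\int Vf^2|u|^2$. By Lemma \ref{l:id}, this reads
\begin{equation}\label{e:basic}
\langle u,Su\rangle+\int hV|u|^2+L(u)-\Lambda(u)\le(b-\beta_m)\|fu\|^2.
\end{equation}
Choose $e$ so that $\int_{\partial B}u\in\R e$. As $V$ is real, $\Ran P$ is invariant under complex conjugation, so it contains both parts $v$ and $w$ in \eqref{e:split}. Using $V\ge0$ and \eqref{e:S}, we find
\begin{align*}
\int\nabla(\tau w)\cdot\nabla w-a\tau|w|^2&\le-\langle\tau w,Sw\rangle=-\langle w,Sw\rangle+\langle(1-\tau)w,Sw\rangle\\
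&\le-\langle w,Sw\rangle+\frac2a\|Sw\|^2+\frac a8\|(1-\tau)w\|^2\\
&\le\langle w,Sw\rangle+\frac a8\|(1-\tau)w\|^2.
\end{align*}
Since $\langle w,Sw\rangle\le\langle u,Su\rangle$, Proposition \ref{p:spin} and \eqref{e:basic} give
\begin{equation}\label{e:tail}
\frac25\int_{B^c}|u|^2\le(b-\beta_m)\|fu\|^2.
\end{equation}
Thus $\beta_m\le b$. If equality held, then $u\in H_0^1(B)$, and $\|\nabla u\|^2\le a\|u\|^2$ would force $u\in\phi\,\C^2$. This is impossible, because $u\in H^2(\R^d)$ and $\phi\notin H^2(\R^d)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ppw}]
Normalize $\lambda_m(\Omega)=a$, and let $P$ project onto the first $m$ real eigenfunctions, extended by zero. Proposition \ref{p:center} holds for this $P$ as well. Otherwise, as in its proof, we obtain smooth invertible $2m\times2m$ matrices $T_y$ whose signs satisfy $\tr(\sigma_*(\dd\Sigma)^d)=0$. Then $\int_{|y|=R}\tr(\sigma_*\Sigma(\dd\Sigma)^{d-1})=0$ for every $R$. But $T_{R\omega}$, and hence $\Sigma_{R\omega}$, tends to $-\sigma\cdot\omega$ in $C^1(\Sp)$. So this integral tends to the nonzero number \eqref{e:degree}, a contradiction.

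Since $Mu$ and $\tau w$ lie in $H_0^1(\Omega)$, the proof of \eqref{e:tail} applies with the Dirichlet Laplacian in place of $H_V$ and $\lambda_{m+1}(\Omega)$ in place of $\beta_m$. This proves the inequality.

In the case of equality, we again obtain $u\in\phi\,\C^2$, so $\phi\in\Ran P$. Then $\phi$ is smooth in $\Omega$, which implies $\Omega\cap\partial B=\emptyset$. Also $C_c^\infty(B)=\phi\,C_c^\infty(B)\subset H_0^1(\Omega)$. Hence $B\setminus\Omega$ has capacity zero, and $H_0^1(\Omega)=H_0^1(B)\oplus H_0^1(\Omega\setminus\overline B)$. The set $\Omega\setminus\overline B$ has $m-1$ eigenvalues in $(0,a]$ and none in $(a,b)$. If $m>1$, it is therefore an equality case for the index $m-1$ with the same normalization, and we iterate. The converse is clear.
\end{proof}

\subsection{Nearly optimal potentials}
Consider bounded periodic potentials $V_n\ge0$, whose lattices may depend on $n$, such that
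\begin{equation}\label{e:near}
\alpha_m[V_n]\to a,\qquad\beta_m[V_n]\to b.
\end{equation}
Write $H_n$ and $P_n$ for the corresponding operators and projections. For a unit ball $B'$, let $\phi_{B'}$ be its ground state and $\Pi_{B'}$ the projection onto $\phi_{B'}$. We call $B'$ a \emph{well} of the sequence if there are real $v_n\in H^2(\R^d)$ with
\[
v_n\to\phi_{B'}\ \text{ in }H^1(\R^d),\qquad(H_n-a)v_n\to0\ \text{ in }L^2(\R^d).
\]
Pairing the second relation with $v_n$ gives $\int V_nv_n^2\to0$. In particular, $V_n\to0$ in measure on $B'$.

\begin{lem}\label{l:well}
Assume \eqref{e:near}.
\begin{enumerate}
\item[(i)] After each $V_n$ is suitably translated, $B$ is a well.
\item[(ii)] Every well $B'$ satisfies $\|1_{B'}P_n-\Pi_{B'}\|\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Dilations by factors tending to $1$ preserve wells, so we may assume $\alpha_m[V_n]=a$. Translate so that Proposition \ref{p:center} holds with $y=0$ and a spinor $u_n$ of norm one. Then $\int_{B^c}|u_n|^2\to0$ by \eqref{e:tail}, and
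\[
\|\nabla u_n\|^2+\langle u_n,(a-H_n)u_n\rangle\le a.
\]
By Rellich's theorem, every subsequence has a further subsequence converging in $L^2$ to an element of $H_0^1(B;\C^2)$ of norm one. Its energy is at least $a$. So the limit lies in $\phi\,\C^2$, the convergence holds in $H^1$, and $(H_n-a)u_n\to0$ by \eqref{e:S}. Take $v_n=e_n\cdot u_n$, where $e_n$ is the direction of $\int\phi u_n$.

(ii) We may take $B'=B$. The gap gives $(1-P_n)v_n\to0$, so $P_n\phi\to\phi$. Let $\psi$ be a Dirichlet eigenfunction of $B$ with eigenvalue $E\ge b$, extended by zero. Since $\phi$ vanishes simply on $\partial B$, we can write $\psi=\zeta\phi$ with $\zeta\in C_c^\infty(\R^d)$. Then, in $L^2(\R^d)$,
\[
(H_n-E)(\zeta v_n)\to(a-E)\zeta\phi-2\nabla\zeta\cdot\nabla\phi-\phi\Delta\zeta=0.
\]
Hence $P_n\psi\to0$. Now let $z_n$ be bounded in $L^2$. Then $P_nz_n$ is bounded in $H^1$, so $(1_BP_n-\Pi_B)z_n$ is precompact in $L^2(B)$. Its inner product with each Dirichlet eigenfunction of $B$ tends to zero. It therefore tends to zero.
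\end{proof}

\begin{prop}\label{p:pack}
Assume \eqref{e:near}, with a fixed lattice $\Gamma$. Some subsequence has wells $B_1,\dots,B_m$ such that the balls $B_i+\gamma$, $1\le i\le m$, $\gamma\in\Gamma$, are pairwise disjoint. Along this subsequence, $P_n$ converges in norm to $\Pi=\sum_{i,\gamma}\Pi_{B_i+\gamma}$.
\end{prop}

\begin{proof}
The translations in Lemma \ref{l:well}(i) can be taken in $Y$. Along a subsequence they converge, and we obtain a well $B_1$. Each $B_1+\gamma$ is then a well, so $P_n\phi_{B_1+\gamma}\to\phi_{B_1+\gamma}$. By Lemma \ref{l:well}(ii), $1_{B_1}\phi_{B_1+\gamma}$ is a multiple of $\phi_{B_1}$. For $\gamma\ne0$, this forces the two balls to be disjoint.

Let $\chi$ be the indicator of $B_1+\Gamma$, and let $\Pi_1=\sum_\gamma\Pi_{B_1+\gamma}$. By periodicity,
\begin{equation}\label{e:chiP}
\|\chi P_n-\Pi_1\|\le\sum_\gamma\|\chi_0(\chi P_n-\Pi_1)\chi_\gamma\|\to0.
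\end{equation}
Indeed, each term tends to zero by Lemma \ref{l:well}(ii), and \eqref{e:decay} holds uniformly in $n$.

We find the other wells by induction on $m$. Let $m>1$ and $V_n'=V_n+b\chi$. By \eqref{e:chiP}, $[\chi,P_n]\to0$ and $P_n\chi P_n\to\Pi_1$ in norm. So $H_{V_n'}$ differs by $o(1)$ in norm from
\[
H_n+bP_n\chi P_n+b(1-P_n)\chi(1-P_n).
\]
On $\Ran(1-P_n)$, this operator is at least $b-o(1)$. In each Floquet fiber, $P_n$ has rank $m$ and $\Pi_1$ has rank one. On that fiber of $\Ran P_n$, the operator thus has $m-1$ eigenvalues at most $a+o(1)$ and one at least $b-o(1)$, uniformly in $k$. Hence $\alpha_{m-1}[V_n']\le a+o(1)$ and $\beta_{m-1}[V_n']\ge b-o(1)$. By Theorem \ref{t:bound}, $V_n'$ satisfies \eqref{e:near} with the index $m-1$.

The induction hypothesis gives wells $B_2,\dots,B_m$ of $V_n'$ with disjoint translates. Their functions $v_n$ satisfy $b\int\chi v_n^2\le\int V_n'v_n^2\to0$. So these balls are disjoint from $B_1+\Gamma$, and they are also wells of $V_n$.

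Finally, \eqref{e:chiP} holds for each of the $m$ wells, which gives $\|\Pi(1-P_n)\|\to0$. Since $\Pi$ and $P_n$ have the same finite rank in every fiber, $\|P_n-\Pi\|\to0$.
\end{proof}

\subsection{The cost of finite contrast}
\begin{prop}\label{p:cost}
Assume \eqref{e:near}, with $\alpha_m[V_n]=a$ and $0\le V_n\le\eps_n^{-2}$. Then $\eps_n\to0$ and
\[
b-\beta_m[V_n]\ge(bc-o(1))\,\eps_n^3.
\]
\end{prop}

\begin{proof}
We suppress the index $n$. Take $u=ve+w$ as in the proof of Lemma \ref{l:well}(i), so that now $\int\phi w=0$. Multiply $u$ by a factor tending to $1$ so that $\int\phi v=1$. If $\eps$ stayed away from zero along a subsequence, $v$ would be bounded in $H^2$ there, contradicting $v\to\phi$. So $\eps\to0$. Passing to a subsequence, we may assume that $\eta:=b-\beta_m$ is $O(\eps^3)$.

The formula $\int_0^1J_\nu(j_{\nu,1}r)^2r\,dr=\frac12J_\nu'(j_{\nu,1})^2$ gives
\begin{equation}\label{e:rellich}
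|\Sp|\,\phi'(1)^2=2a,\qquad\|f\phi\|^2=a/b,
\end{equation}
where the derivative is taken from inside $B$.

\emph{Step 1: $\|w\|_{H^1(B)}=o(\|w\|)$.} We may assume $w\ne0$. The functions $\hat w=w/\|w\|$ are bounded in $H^1$, and they tend to zero in $L^2(B)$ by Lemma \ref{l:well}(ii). Pass to any subsequence with a weak $H^1$ limit $w_\infty$; it vanishes on $B$. Let $\zeta(r)$ equal $1$ on $B$ and decrease linearly to $0$ at $r=1+t$. Since $V\ge0$,
\[
\|\nabla(\zeta\hat w)\|^2\le\langle\zeta^2\hat w,H_V\hat w\rangle+\|\hat w\nabla\zeta\|^2.
\]
As $\|H_V\hat w\|\le a$, it follows that
\[
\limsup\int_B|\nabla\hat w|^2\le a\|w_\infty\|_{L^2(r<1+t)}+t^{-2}\|w_\infty\|_{L^2(r<1+t)}^2.
\]
By Poincar\'e's inequality, the last term is at most $C\int_{1<r<1+t}|\nabla w_\infty|^2$. Let $t\to0$.

\emph{Step 2: removal of the spin--orbit term.} A bar denotes the mean over spheres. For any $t>0$, apply Lemma \ref{l:alg} with $\mu=t\lambda+1/t\ge2\ell$ and sum over $\ell$:
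\[
2\int_\Sp u\cdot Ku\le\frac4t\|v-\bar v\|_\Sp^2+t\|\nabla_\Sp w\|_\Sp^2+\frac1t\|w\|_\Sp^2.
\]
Inside $B$, let $t\to\infty$ sufficiently slowly and use Step 1. Outside $B$, take $t=3/5$. Since $\rho$ is bounded, $\rho\le r^{-2}$, and $\|\nabla w\|^2\le a\|w\|^2$, we get
\[
\Lambda(u)\le\frac{20}3\int_{B^c}(v-\bar v)^2+\Big(\frac{3a}5+\frac53+o(1)\Big)\|w\|^2+o\big(\|v-\phi\|^2\big).
\]
Now $\frac{3a}5+\frac53<7.6<3c$, while $L(w)\ge(3c-o(1))\|w\|^2$ by Step 1. So \eqref{e:basic} and \eqref{e:rellich} give
\begin{equation}\label{e:v}
\langle v,Sv\rangle+\int hVv^2+L(v)-\frac{20}3\int_{B^c}(v-\bar v)^2\le\frac ab\,\eta+o(\eps^3)+o\big(\|v-\phi\|^2\big).
\end{equation}
As $3c>7.8$, the last two terms on the left add up to at least $L(v)/10$. In $B$, the weights $\phi^2$ and $h\phi^2$ are comparable to $(1-r)^2$ and $(1-r)^4$. Hardy's inequality near $\partial B$ and Poincar\'e's inequality on a smaller ball, applied to $v/\phi$, therefore give
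\[
\|v-\phi\|^2=\min_t\|v-t\phi\|^2\le CL(v).
\]
From \eqref{e:v} and \eqref{e:S}, we conclude that
\begin{gather}
\|v-\phi\|+\|Sv\|=O(\eps^{3/2}),\label{e:rate}\\
L_B(v)+\int hVv^2+3c\int_{B^c}\bar v^2\le\frac ab\,\eta+o(\eps^3).\label{e:v2}
\end{gather}

\emph{Step 3: reduction to the boundary layer.} The function $\kappa(r)=-\phi^2r^{d-1}h'$ is positive on $(0,1)$, decreasing near $1$, and $O((1-r)^3)$. Fix a smooth function $0\le\zeta\le1$ that equals $0$ for $r\le\frac14$ and $1$ for $r\ge\frac12$. Define $\tilde h\in W^{2,\infty}(B)$ by
\[
\tilde h=h\quad\text{for }r\ge1-\eps,\qquad-\phi^2r^{d-1}\tilde h'=\kappa(1-\eps)\,\zeta\quad\text{for }r<1-\eps.
\]
For small $\eps$ we have $0\le\tilde h\le h$ and $\tilde h=O(\eps^2)$. The function $z=v/\phi$ solves $\dv(\phi^2\nabla z)=\phi(Vv+Sv)$ in $B$. Multiply by $\tilde hz$ and integrate by parts twice. The boundary terms vanish because $\tilde h$ vanishes to second order on $\partial B$. Since also $\int_B\dv(\phi^2\nabla\tilde h)=0$, we obtain
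\[
\int_B\tilde h\big(\phi^2|\nabla z|^2+Vv^2\big)=\frac12\int_B\dv(\phi^2\nabla\tilde h)(z^2-1)-\int_B\tilde h\,v\,Sv.
\]
The last integral is $O(\eps^{7/2})$. The divergence is $O(\eps^3)$ for $\frac14\le r\le\frac12$, where $z\to1$ in $L^2$. It equals $(6c+O(\eps))\phi^2$ for $1-\eps<r<1$, where $v^2$ and $\phi^2$ have integrals $O(\eps^3)$ by \eqref{e:rate}. It vanishes elsewhere. Using $\overline{v^2}\ge\bar v^2$, we deduce from \eqref{e:v2} that
\begin{equation}\label{e:layer}
3c\int_{r>1-\eps}(\bar v^2-\phi^2)\le\frac ab\,\eta+o(\eps^3).
\end{equation}

\emph{Step 4: the limiting profile.} The negative part of $v$ satisfies $v_-\le|v-\phi|$. Testing the equation $\Delta v=Vv+Sv-av$ with $v_-$ and using \eqref{e:rate} gives $\|v_-\|_{H^1}^2=O(\eps^3)$. By the trace inequality, $\int_{|r-1|<l\eps}v_-^2=O(\eps^4)$ for each fixed $l$. Set
\[
U_\eps(s)=\frac{\bar v(1-\eps s)}{\eps|\phi'(1)|}.
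\]
By \eqref{e:rate}, $\limsup\|U_\eps-s_+\|_{L^2(-l,l)}$ is bounded independently of $l$, where $s_+=\max(s,0)$. Average the equation for $v$ over spheres and use $-v_-\le\eps^2Vv\le v+v_-$. This gives
\[
-o(1)\le U_\eps''-\frac{(d-1)\eps}{1-\eps s}\,U_\eps'\le U_\eps+o(1),
\]
with errors tending to zero in $L^2_{\rm loc}(\R)$. Thus $U_\eps$ is bounded in $H^2_{\rm loc}$, and a subsequence converges locally uniformly to a function $U$ with
\[
0\le U''\le U,\qquad U-s_+\in L^2(\R).
\]
A convex, square integrable function on a half-line is nonnegative, and it tends to zero at infinity together with its derivative. Hence $U(1)\ge1$, and $U,U'\to0$ at $-\infty$. The function $\exp(s)(U'-U)$ is nonincreasing and tends to zero at $-\infty$, so $U'\le U$. Therefore $U(s)\ge\exp(s-1)$ for $s\le1$. By Fatou's lemma and \eqref{e:rellich},
\[
\liminf\eps^{-3}\int_{r>1-\eps}(\bar v^2-\phi^2)\ge2a\Big(\int_{-\infty}^1\exp(2s-2)\,ds-\int_0^1s^2\,ds\Big)=\frac a3.
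\]
Together with \eqref{e:layer}, this gives $\liminf\eta/\eps^3\ge bc$.
\end{proof}

Spherical wells with steep walls attain this constant.

\begin{lem}\label{l:constr}
Fix $0<R<R_{m,\Gamma}$. For large $V_+$, there is a potential in $\ad(\Gamma,V_+)$ with
\[
\frac{\beta_m}{\alpha_m}\ge\frac ba\Big(1-c\,(R^2V_+)^{-3/2}-O(V_+^{-2})\Big).
\]
\end{lem}

\begin{proof}
Let $V$ vanish on the balls of radius $R$ concentric with those of an optimal packing, and let $V=V_+$ elsewhere. Dilate so that these balls have radius $1$, and put $\eps=(R^2V_+)^{-1/2}$. Consider $-\Delta+\eps^{-2}1_{B^c}$ on the ball of radius $R_{m,\Gamma}/R>1$. By Dirichlet--Neumann bracketing, for small $\eps$, $\alpha_m$ is at most its first Dirichlet eigenvalue and $\beta_m$ is at least its second Neumann eigenvalue. By monotone convergence of forms, these eigenvalues tend to $a$ and $b$. They belong to the Bessel orders $\nu=d/2-1$ and $\nu=d/2$, respectively.

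Let $E$ be either eigenvalue, let $r^{(1-d)/2}z(r)$ be the radial factor of its eigenfunction, and put $n=\nu^2-\frac14$. For $r>1$, $z$ is a combination of $\sqrt rK_\nu(\kappa r)$ and $\sqrt rI_\nu(\kappa r)$, where $\kappa^2=\eps^{-2}-E$. At $r=1$, the second term is exponentially small relative to the first. Hence $-z'(1)/z(1)=\kappa+n/(2\kappa)+O(\kappa^{-2})$, that is,
\[
-z(1)/z'(1)=\eps+\tfrac12(E-n)\eps^3+O(\eps^4).
\]
For $r<1$, $z$ is a multiple of $\sqrt rJ_\nu(\sqrt E\,r)$, which solves $z''=-(E-n/r^2)z$ and vanishes at $1+t:=j_{\nu,1}/\sqrt E$. Taylor expansion about this zero gives
\[
-z(1)/z'(1)=t+\tfrac13(E-n)t^3+O(t^4).
\]
Comparing the two expressions, we find
\[
E=\frac{j_{\nu,1}^2}{(1+t)^2},\qquad t=\eps+\tfrac16(j_{\nu,1}^2-n)\eps^3+O(\eps^4).
\]
From $\nu=d/2-1$ to $\nu=d/2$, the quantity $j_{\nu,1}^2-n$ increases by $\delta-d+1=3c$. The claim follows.
\end{proof}

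\subsection{The high contrast limit}
\begin{proof}[Proof of Theorem \ref{t:asym}]
Let $V_n$ be maximizers for bounds $V_{+,n}\to\infty$, and put
\[
R_n=\Big(\frac a{\alpha_m[V_n]}\Big)^{1/2},\qquad\vartheta_n=1-\frac{a\,\beta_m[V_n]}{b\,\alpha_m[V_n]}>0.
\]
Lemma \ref{l:constr} gives $\limsup V_{+,n}^{3/2}\vartheta_n\le cR_{m,\Gamma}^{-3}$. In particular $\vartheta_n\to0$. So Proposition \ref{p:cost} applies to $R_n^2V_n(R_n\,\cdot)$, with $\eps_n^{-2}=R_n^2V_{+,n}$, and yields
\[
V_{+,n}^{3/2}\vartheta_n\ge(c-o(1))R_n^{-3}.
\]
Hence $\liminf R_n\ge R_{m,\Gamma}$. The sequence $R_n$ is bounded, since $\alpha_m[V_n]\ge\alpha_1[0]>0$. If a subsequence converges to $R$, apply Proposition \ref{p:pack} to $R^2V_n(R\,\cdot)$. Undoing the dilation, we obtain a $\Gamma$-periodic packing with $m$ balls of radius $R$ per cell, so $R\le R_{m,\Gamma}$. Thus $R_n\to R_{m,\Gamma}$, the packing is optimal, and the two convergence statements follow.

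We have also shown that $V_{+,n}^{3/2}\vartheta_n\to cR_{m,\Gamma}^{-3}$. Since
\[
G_m[V_n]=g_d-\frac{4ab}{(a+b)^2}\,\vartheta_n+O(\vartheta_n^2),
\]
this proves \eqref{e:asym}.
\end{proof}

\subsection{Optimization over lattices}
\begin{cor}\label{c:lat}
Let $\Gamma_0$ and $\Gamma$ be lattices of equal covolume. Then $G^\star_{m,\Gamma_0,V_+}>G^\star_{m,\Gamma,V_+}$ for all sufficiently large $V_+$ in each of the following cases.
\begin{enumerate}
\item[(i)] $d=2$, $\Gamma_0$ is a sublattice of index $m$ in a triangular lattice, and $\Gamma$ is not.
\item[(ii)] $d=3$, $m=1$, $\Gamma_0$ is face-centered cubic, and $\Gamma$ is not.
\end{enumerate}
\end{cor}

\begin{proof}
By \eqref{e:asym}, it suffices to show that $R_{m,\Gamma_0}>R_{m,\Gamma}$. Up to similarity, the triangular packing is the unique densest periodic packing of equal disks \cite{FT}. Likewise, the face-centered cubic packing is the unique densest lattice packing in $\R^3$, by a theorem of Gauss; see \cite{CS}.
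\end{proof}

Case (i) selects the triangular lattice for $m=1$, and the rectangular lattice of aspect ratio $\sqrt3$ for $m=2$. These are the lattices found numerically in \cite{KO} at $V_+=100$.

\section{Conclusion and discussion}\label{s:disc}
In one dimension, the problem for the $m$-th gap reduces exactly to the problem for the first gap. In two and three dimensions, the ball gives the sharp bound for every gap and every lattice. The index and the lattice first enter at order $V_+^{-3/2}$, and only through the packing radius.

We have not proved Theorems \ref{t:bound}--\ref{t:ppw} for $d\ge4$. The proof of Proposition \ref{p:center} carries over with larger Clifford matrices, but the exterior estimate in Proposition \ref{p:spin} depends on the values in \eqref{e:num}. Our results also leave open whether maximizers in dimension $d\ge2$ take only two values at finite contrast, and whether the optimal barrier width in one dimension is unique.

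\appendix
\section{Estimates for the Bessel quotient}\label{s:app}
We use the product formula method of \cite{AB92}. For $d=2$, these estimates also appear in \cite[Section 3]{HSZZ}.

\begin{proof}[Proof of Lemma \ref{l:bessel}]
Let $\nu=d/2-1$, $a_k=j_{\nu,k}^2/a$, and $b_k=j_{\nu+1,k}^2/b$, so that $a_1=b_1=1$. The functions $J_\nu(\sqrt a\,e^t)$ and $J_{\nu+1}(\sqrt b\,e^t)$ vanish at $t=0$. They solve $z''+Wz=0$ with $W=ae^{2t}-\nu^2$ and $W=be^{2t}-(\nu+1)^2$, respectively. The second coefficient is the larger one for $t\ge0$, because $\delta>d-1$. By Sturm comparison, $1<b_k<a_k$ for $k\ge2$.

Up to positive constant factors, $\phi$ and $f$ are given on $[0,1]$ by
\[
\prod_{k\ge1}\Big(1-\frac{r^2}{a_k}\Big)\qquad\text{and}\qquad r\prod_{k\ge2}\frac{1-r^2/b_k}{1-r^2/a_k}.
\]
This proves the analyticity and positivity of $f/r$. The equation $\Delta\phi=-a\phi$ at the origin gives $\sum_k1/a_k=a/(2d)$. Therefore
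\[
p=\sum_{k\ge1}\frac{2r^2}{a_k-r^2}\ge\frac{2r^2}{1-r^2}+\Big(\frac ad-2\Big)r^2,
\]
and $a/d-2\ge(d-2)/2$ by \eqref{e:num}.

Next, $f$ satisfies
\[
f''+\Big(\frac{d-1}r+\frac{2\phi'}\phi\Big)f'+\Big(\delta-\frac{d-1}{r^2}\Big)f=0.
\]
Since $\phi'/\phi=-(1-r)^{-1}+O(1)$, letting $r\to1$ gives $f'(1)=0$ and $f''(1)=-c$. This is the expansion of $h$. Finally,
\[
\frac{1-q}{r^2}=\sum_{k\ge2}\frac{2(a_k-b_k)}{(a_k-r^2)(b_k-r^2)}
\]
is increasing in $r$, and it equals $1$ at $r=1$ because $f'(1)=0$. Hence $q\ge1-r^2$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AB92} M. S. Ashbaugh and R. D. Benguria, A sharp bound for the ratio of the first two eigenvalues of Dirichlet Laplacians and extensions, \emph{Ann. of Math.} 135 (1992), 601--628.
\bibitem{AB93} M. S. Ashbaugh and R. D. Benguria, Isoperimetric bounds for higher eigenvalue ratios for the $n$-dimensional fixed membrane problem, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 123 (1993), 977--985.
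\bibitem{Connes} A. Connes, Non-commutative differential geometry, \emph{Publ. Math. IH\'ES} 62 (1985).
\bibitem{CS} J. H. Conway and N. J. A. Sloane, \emph{Sphere Packings, Lattices and Groups}, 3rd ed., Springer, 1999.
\bibitem{Eastham} M. S. P. Eastham, \emph{The Spectral Theory of Periodic Differential Equations}, Scottish Academic Press, 1973.
\bibitem{FT} L. Fejes T\'oth, \emph{Lagerungen in der Ebene, auf der Kugel und im Raum}, Springer, 1953.
\bibitem{Hopf} H. Hopf, \"Uber die Sehnen ebener Kontinuen und die Schleifen geschlossener Wege, \emph{Comment. Math. Helv.} 9 (1937), 303--319.
\bibitem{HSZZ} L.-H. Huang, Z. Song, Y. Zhou and W. Zou, On the planar Payne--P\'olya--Weinberger conjecture for ratios of consecutive Dirichlet eigenvalues, arXiv:2611.40467.
\bibitem{JM} R. Johnson and J. Moser, The rotation number for almost periodic potentials, \emph{Comm. Math. Phys.} 84 (1982), 403--438.
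\bibitem{KO} C.-Y. Kao and B. Osting, Extremal spectral gaps for periodic Schr\"odinger operators, arXiv:1805.04210.
\bibitem{LTZ} Y. Li, Q. Tang and H. Zhang, The Ashbaugh--Benguria reciprocal-gap conjecture for Dirichlet eigenvalues, arXiv:2607.01135.
\bibitem{Loring} T. A. Loring, A guide to the Bott index and localizer index, arXiv:1907.11791.
\bibitem{PPW} L. E. Payne, G. P\'olya and H. F. Weinberger, On the ratio of consecutive eigenvalues, \emph{J. Math. and Phys.} 35 (1956), 289--298.
\bibitem{Shi} J. Shi, A sharp bound for the fourth consecutive Dirichlet eigenvalue ratio, arXiv:2612.08066.
\bibitem{SH} O. Sigmund and K. Hougaard, Geometric properties of optimal photonic crystals, \emph{Phys. Rev. Lett.} 100 (2008), 153904.
\bibitem{SZ} Z. Song and R. Zhang, A sharp isoperimetric bound for the ratio of the fifth and fourth eigenvalues of Dirichlet Laplacian, arXiv:2610.31088.
\bibitem{VW} C. Vafa and E. Witten, Eigenvalue inequalities for fermions in gauge theories, \emph{Comm. Math. Phys.} 95 (1984), 257--276.
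\bibitem{toric} New geometric receipts for design of photonic crystals and metamaterials: optimal toric packings, preprint, arXiv:2410.17424.
\end{thebibliography}

\end{document}
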